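\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title[Stability of a uniform magnetic field]{On the stability of a uniform magnetic field in three dimensional electron magnetohydrodynamics}
\author{Claude}
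\date{Autonomous unpublished manuscript}
\keywords{Electron magnetohydrodynamics, dispersive estimates, global existence, scattering}

\begin{document}

\begin{abstract}
We study electron magnetohydrodynamics without resistivity, $\partial_tB+\nabla\times((\nabla\times B)\times B)=0$, on $\R^3$. Linearized at a uniform field, this system has the dispersion relation of the higher dimensional Benjamin--Ono equation. We prove decay estimates for the linear flow that need little more than half a spatial weight. From them we deduce that small, smooth, localized perturbations of a uniform field exist for all time, decay like $1/t$ and scatter. No symmetry is assumed. The rate is optimal: it is attained along the field lines, where the solution converges to a force-free profile.
\end{abstract}

\maketitle

\section{Introduction}

The equations of electron magnetohydrodynamics without resistivity are
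\begin{equation}\label{EMHD}\tag{EMHD}
\begin{cases}
\partial_tB+\nabla\times\big((\nabla\times B)\times B\big)=0,\qquad x\in\R^3,\ t\in\R,\\
\dv B=0.
\end{cases}
\end{equation}
They describe a plasma at scales where the magnetic field $B$ is carried by the electrons alone, and go back to Lighthill \cite{L}. The basic equilibrium is a uniform field, so we write $B=e_3+b$. With
$$
K:=\nabla\times,\qquad A:=\partial_3K,\qquad Q(u,w):=K(Ku\times w),
$$
the problem becomes
\begin{equation}\label{eq}
\partial_tb+Ab=-Q(b,b),\qquad \dv b=0,\qquad b(\cdot,0)=b_0.
\end{equation}

The system is quasilinear of second order, and energy estimates lose a derivative. Resistivity removes this difficulty; see Chae, Degond and Liu \cite{CDL}, and Dai \cite{Dai} for a global result near a uniform field in a two dimensional model with partial resistivity. Without it, there are smooth solutions that blow up \cite{CW}, and Jeong and Oh \cite{JO1,JO3} showed that the Cauchy problem can be ill-posed near fields that vanish. Near a uniform field, the same authors \cite{JO2} used local smoothing to prove local well-posedness for nontrapping data in a variant of $H^s(\R^3)$, $s>7/2$. In ideal magnetohydrodynamics, the global stability of a uniform field has been known since Bardos, Sulem and Sulem \cite{BSS}. For \eqref{eq} on $\R^3$, as far as we know, only the local theory was available, even for small data in $C_c^\infty$. Our purpose is to solve the global problem for small localized data.

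On divergence free fields, the projections $\Pi_\pm:=\frac12(1\pm K|D|^{-1})$ diagonalize the curl, and
$$
e^{-tA}=e^{-it\omega(D)}\Pi_++e^{it\omega(D)}\Pi_-,\qquad \omega(\xi):=\xi_3|\xi|.
$$
Thus the linear waves, known as whistlers, solve the linear higher dimensional Benjamin--Ono equation. Hickman, Linares, Ria\~no, Rogers and Wright \cite{HLRRW} found the sharp decay rates for that equation, $|t|^{-1}$ in three dimensions and $|t|^{-5/6}$ in two. They exploited the form $r^2\sigma_3$ that the phase takes in polar coordinates, and then fed the resulting space--time bounds into an energy estimate. We take their work as our point of departure.

The rate $1/t$ is just enough for our energy estimates, provided that it is recovered for the nonlinear solution with no loss at all. The estimate of \cite{HLRRW} is for $L^1$ data, which costs more than $3/2$ powers of $\jb x$ in $L^2$. We first use the scaling and axial symmetries to lower this to $1/2+\eta$. A direct estimate of the nonlinearity narrowly fails to propagate such a weight, and two structural facts close the gap. All space--time resonances between nonzero frequencies lie in the plane $\xi_3=0$. In that plane, waves with the same group velocity have the same eigenvalue of the curl, so they add up to a force-free field, on which $Q$ vanishes.

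\subsection{Main results}
Let $\Omega:=x_1\partial_2-x_2\partial_1$, and let $\Gamma^\alpha$ denote a product of $|\alpha|$ factors taken from $\{x\cdot\nabla,\Omega\}$. We begin with the linear estimate.

\begin{theorem}\label{linear}
There is an integer $k_0$ with the following property. Let $0<\eta\le1/10$ and
$$
\|g\|_{\cD}:=\sum_{|\alpha|\le k_0}\|\jb x^{1/2+\eta}\,\Gamma^\alpha g\|_{L^2}.
$$
Then there is a constant $C\equiv C(\eta)$ such that
\begin{align*}
|e^{it\omega(D)}g(x)|&\le C\big(|t|^{-1}\jb{x/t}^{-2}+|t|^{-1-\eta/2}\big)\|g\|_{\cD},\\
\|e^{it\omega(D)}g\|_{L^4}&\le C|t|^{-3/4+\eta}\|g\|_{\cD}
\end{align*}
whenever $t\ne0$ and $\widehat g$ is supported in $\{1/4\le|\xi|\le4\}$.
\end{theorem}

For the nonlinear problem we take real data in the space $X^n$ with norm
$$
\|u\|_{X^n}:=\sum_{|\mu|+|\nu|\le n}\|x^\mu\partial^\nu u\|_{L^2}.
$$

\begin{theorem}\label{main}
There are an integer $n$ and constants $\eps_0,C>0$ such that the following holds. If $\dv b_0=0$ and $\eps:=\|b_0\|_{X^n}\le\eps_0$, then \eqref{eq} has a unique global solution $b\in L^\infty_{\rm loc}(\R;X^n)\cap C(\R;X^{n-1})$. It satisfies $\|b(t)\|_{H^{n/2}}\le C\eps$ and
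$$
\sum_{|\nu|\le2}|\partial^\nu b(x,t)|\le \frac{C\eps}{\jb t}\Big\langle\frac{x}{\jb t}\Big\rangle^{-2}.
$$
Moreover, $e^{tA}b(t)$ converges in $H^{n/2}$ to limits $f^\pm$ as $t\to\pm\infty$, and
$$
\|b(t)-e^{-tA}f^\pm\|_{L^2}\le C\eps\jb t^{-1/2},\qquad \pm t\ge0.
$$
\end{theorem}

The slowest part of the solution is a beam along the $x_3$-axis, and we can identify it. Write $e_\varphi:=(\cos\varphi,\sin\varphi)$.

\begin{theorem}\label{beam}
Let $b$ be as in Theorem~\ref{main}. Then $\widehat{f^+}$ is continuous away from the $\xi_3$-axis and, locally uniformly in $y\in\R^2$ and $s\ne0$,
$$
\lim_{t\to\infty}t\,b(y,st,t)=U_s(y):=\frac{|s|}{4\pi^2}\int_0^{2\pi}e^{i|s|y\cdot e_\varphi}\,\widehat{\Pi_{\sgn s}f^+}(|s|e_\varphi,0)\,d\varphi.
$$
As a field on $\R^3$ independent of $x_3$, the profile satisfies $\nabla\times U_s=sU_s$. If $b_0=\eps\phi$, where $\int\phi\,dx_3\not\equiv0$ and $\eps$ is small enough depending on $\phi$, then $U_s\not\equiv0$ for some $s$. In particular, $\liminf_{t\to\infty}t\|b(t)\|_{L^\infty}>0$.
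\end{theorem}

We add three comments.
\begin{enumerate}
\item The general tools come from several places. We use vector fields \cite{Kl}, normal forms \cite{Sh} and space--time resonances \cite{GMS,GNT}. Combining the last of these with only the scaling and axial symmetries is an idea of Guo, Huang, Pausader and Widmayer \cite{GHPW,GPW}, developed for rotating fluids; see also Ren and Tian \cite{RT}. The Euler--Coriolis system has no derivative loss, and its scaling does not involve time.
\item Our energy estimate is a time dependent version of the multiplier method of Doi \cite{Doi}. That local smoothing in the direction of the field compensates the derivative loss in \eqref{EMHD} was shown in \cite{JO2}. The vanishing of interactions between helical waves with the same eigenvalue is classical; see \cite{Wa}.
\item The integer $n$ is very large and we have not tried to reduce it. The proof relies on scaling invariance, so it does not cover the Hall-MHD system.
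\end{enumerate}

Section~\ref{osc} contains three estimates for oscillatory integrals, and Section~\ref{lin} the proof of Theorem~\ref{linear}. Theorems~\ref{main} and~\ref{beam} are proved in Sections~\ref{nonlin} and~\ref{asym}. The algebraic computation of the resonances is left to an appendix. Throughout, $\|\cdot\|_p$ is the norm of $L^p(\R^3)$, $\widehat g(\xi)=\int e^{-ix\cdot\xi}g(x)\,dx$, and $P_\lambda$, $\lambda\in2^{\mathbb Z}$, are radial Littlewood--Paley projections to $\lambda/2\le|\xi|\le2\lambda$.

\section{The oscillatory integrals}\label{osc}

With $\sigma:=\xi/|\xi|$, a computation in cylindrical coordinates gives
\begin{equation}\label{hess}
\det\Hess\omega(\xi)=\sigma_3(3\sigma_3^2-1).
\end{equation}
The gradient of this function does not vanish on its zero set. Hence the Hessian always has rank at least two.

We will use the two dimensional case of \cite[Proposition 3.1]{HLRRW}: if $\psi$ is smooth and supported in $[1/2,2]$, then
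\begin{equation}\label{2d}
\sup_{x\in\R^2}\Big|\int_{\R^2}\psi(|\zeta|)\,e^{i(t\zeta_1|\zeta|+x\cdot\zeta)}\,d\zeta\Big|\lesssim|t|^{-5/6}.
\end{equation}
By scaling and Young's inequality, $\psi(|\zeta|)$ may be replaced by any $a$ supported in a fixed annulus, at the cost of a factor $\|a\|_{C^2}$. Our first lemma shows that a factor $\partial_3$ improves on the $L^4_{t,x}$ Strichartz estimate of \cite{HLRRW}.

\begin{lemma}\label{str}
We have $\|\partial_3e^{it\omega(D)}P_\lambda g\|_{L^3_t(\R,L^4_x)}\lesssim\lambda^{13/12}\|g\|_2$.
\end{lemma}

\begin{proof}
By scaling we take $\lambda=1$. We claim that
\begin{equation}\label{43}
\Big|\int\xi_3\,a(\xi)\,e^{i(t\omega(\xi)+x\cdot\xi)}\,d\xi\Big|\lesssim|t|^{-4/3}
\end{equation}
for axisymmetric $a\in C_c^\infty(\R^3\setminus\{0\})$. We may take $|t|\ge1$. Near the axis, \eqref{hess} and stationary phase give $O(|t|^{-3/2})$, so we may suppose that $\rho:=|(\xi_1,\xi_2)|\sim1$ on the support of $a$. Write $x=(y,x_3)$. The angular integral produces
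$$
J_0(|y|\rho)=\sum_\pm e^{\pm i|y|\rho}j_\pm(|y|\rho),\qquad |j_\pm^{(l)}(r)|\lesssim\jb r^{-1/2-l}.
$$
Applying \eqref{2d} in the variables $(\xi_3,\rho)$ bounds the integral by $\jb y^{-1/2}|t|^{-5/6}$. Alternatively, we can first integrate by parts using
$$
\xi_3e^{it\omega}=\frac{|\xi|}{it\rho}\,\partial_\rho e^{it\omega},
$$
and then \eqref{2d} gives $|t|^{-1}\jb y^{1/2}|t|^{-5/6}$. The geometric mean of the two bounds is \eqref{43}.

Interpolating with Plancherel's theorem, $\partial_3^2P_1^2e^{it\omega(D)}$ maps $L^{4/3}$ to $L^4$ with norm $O(|t|^{-2/3})$. The lemma follows by the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality.
\end{proof}

Next we pass to polar coordinates as in \cite{HLRRW}, but integrate in the radius first. This gives decay with no angular regularity.

\begin{lemma}\label{crude}
Let $0<\eta<1/2$, and let $\widehat g$ be supported in a fixed annulus. Then
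$$
\|e^{it\omega(D)}g\|_\infty\lesssim|t|^{-1/2+\eta}\|g\|_2^{1/2}\big(\|g\|_2+\|x\cdot\nabla g\|_2\big)^{1/2},\qquad t\neq 0.
$$
\end{lemma}

\begin{proof}
Put $G_\sigma(r):=r^2\widehat g(r\sigma)$ for $r>0$, and extend it by zero. By the dispersive estimate for the Schr\"odinger equation on the line,
$$
\Big|\int e^{i(t\sigma_3r^2+rx\cdot\sigma)}G_\sigma(r)\,dr\Big|\lesssim\jb{t\sigma_3}^{-1/2}\|\widehat{G_\sigma}\|_{L^1}\lesssim|t\sigma_3|^{-1/2+\eta}\|G_\sigma\|_{L^2}^{1/2}\|G_\sigma'\|_{L^2}^{1/2}.
$$
Now integrate over the sphere and use H\"older's inequality with exponents $2,4,4$.
\end{proof}

Finally we need estimates that are stable under perturbation of the phase.

\begin{lemma}\label{pert}
There is an integer $k_1$ with the following property. Let $\xi^0\ne0$ and let $\psi$ be a smooth map into $\R^l$ defined near $\xi^0$. Then there are a neighbourhood $\cU$ of $\xi^0$ and $c>0$ such that, for $|s|\le c$, $|t|\ge1$ and $a\in C_c^\infty(\cU)$ with $\|a\|_{C^{k_1}}\le1$, the integral
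$$
I(x):=\int e^{i(t\Psi(\xi)+x\cdot\xi)}a(\xi)\,d\xi,\qquad\Psi:=\omega+s\cdot\psi,
$$
satisfies
$$
|I(x)|\lesssim|t|^{-1}\jb{x/t}^{-2}\quad\text{and}\quad\|I\|_4^4\lesssim|t|^{-3}\log^2(2+|t|).
$$
If $\det\Hess\omega(\xi^0)\ne0$, then also $\|I\|_\infty\lesssim|t|^{-3/2}$.
\end{lemma}

\begin{proof}
Choose linear coordinates $\xi=(\xi',\xi'')\in\R^2\times\R$ in which the $2\times2$ Hessian $\Hess'\omega(\xi^0)$ is invertible. Stationary phase in $\xi'$ gives $|I|\lesssim|t|^{-1}$. If $|x|\gg|t|$, integration by parts gives $|I|\lesssim|x|^{-2}$. This proves the first bound. In the nondegenerate case, stationary phase gives the last bound, and the $L^4$ bound follows from it and $\|I\|_2\lesssim1$.

Suppose then that $\det\Hess\omega(\xi^0)=0$. By Plancherel's theorem, $\|I\|_4^4$ is a constant multiple of
$$
\iiint e^{itG}\,a(\xi)\,\overline{a(\xi+h)}\,\overline{a(\xi+k)}\,a(\xi+h+k)\,d\xi\,dh\,dk,
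$$
where $G:=\Psi(\xi)-\Psi(\xi+h)-\Psi(\xi+k)+\Psi(\xi+h+k)$. The quadratic part of $G$ in $(h,k)$ is $h\cdot\Hess\Psi(\xi)k$. So $G$ has a unique small critical point in $(h',k')\in\R^4$, and this is nondegenerate. Call the critical value $G_*(\xi,h'',k'')$.

If $h''=0$, the critical point is given by $h'=0$ and $\nabla'\Psi(\xi+k)=\nabla'\Psi(\xi)$, and so $G_*=0$. The same holds if $k''=0$. Therefore $G_*=h''k''m(\xi,h'',k'')$ with $m$ smooth. From the quadratic part we read off that
$$
m(\xi,0,0)=\det\Hess\Psi(\xi)/\det\Hess'\Psi(\xi).
$$
By \eqref{hess}, some fixed directional derivative of $m$ in $\xi$ is bounded away from zero if $\cU$ and $c$ are small.

Stationary phase in $(h',k')$ \cite[Theorem 7.7.6]{H1} gives $t^{-2}e^{itG_*}\tilde a(\xi,h'',k'')+O(|t|^{-3})$, where $\tilde a$ is compactly supported and bounded in $C^1$. Integrating by parts in $\xi$, we obtain
$$
\|I\|_4^4\lesssim|t|^{-3}+t^{-2}\int_{|h''|,|k''|\le1}\jb{th''k''}^{-1}dh''dk''\lesssim|t|^{-3}\log^2(2+|t|).\qedhere
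$$
\end{proof}

\section{Proof of Theorem~\ref{linear}}\label{lin}

Take $k_0:=k_1+2$ and $\|g\|_{\cD}=1$. For $|t|\le1$ the estimates follow from Bernstein's inequality, so let $|t|\ge1$.

Near a point off the $\xi_3$-axis, we use coordinates $z'=(\log|\xi|,\varphi)$ and $z''=\sigma_3$, where $\varphi$ is the azimuthal angle. Near a point on the axis we use $z'=\log|\xi|$ and $z''=(\sigma_1,\sigma_2)$. In both cases the derivatives $\partial_{z'}$ are among $\xi\cdot\nabla_\xi$ and $\Omega$. By a partition of unity, we may suppose that $\widehat g$ is supported in a small neighbourhood $\cU$ to which Lemma~\ref{pert} applies with $\psi=z''$. Expanding in a Fourier series,
\begin{equation}\label{modes}
\widehat g=\chi\sum_{k\in\mathbb Z^3}c_ke^{i(k'\cdot z'+k''\cdot z'')},\qquad\sum_k\jb{k'}^{2k_0}\jb{k''}^{1+2\eta}|c_k|^2\lesssim1,
\end{equation}
where $\chi\in C_c^\infty(\cU)$. The bound holds because $H^{1/2+\eta}$ is locally invariant under diffeomorphisms.

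The part $g_{\rm far}$ with $|k''|>c|t|$ satisfies $\|g_{\rm far}\|_2+\|x\cdot\nabla g_{\rm far}\|_2\lesssim|t|^{-1/2-\eta}$. By Lemma~\ref{crude}, with $\eta/2$ in place of $\eta$, its evolution is $O(|t|^{-1-\eta/2})$ in $L^\infty$. By H\"older's inequality it is $O(|t|^{-3/4})$ in $L^4$.

To each remaining term we apply Lemma~\ref{pert}, with $s=k''/t$ and amplitude $\chi e^{ik'\cdot z'}$. Off the axis $k''$ is one dimensional, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{l1}
\sum_k\jb{k'}^{k_1}|c_k|\lesssim1,
\end{equation}
and both estimates follow by summing.

Near the axis the Hessian is nondegenerate. For dyadic $J\lesssim|t|$ we have
$$
\sum_{\jb{k''}\sim J}\jb{k'}^{k_1}|c_k|\lesssim J^{1/2-\eta}.
$$
Hence the terms with $\jb{k''}\sim J$ contribute $O(|t|^{-3/2}J^{1/2-\eta})$ in $L^\infty$. They contribute $O(J^{-1/2-\eta})$ in $L^2$, and so $O(|t|^{-3/4}J^{-\eta})$ in $L^4$. The sum over $J$ is $O(|t|^{-1-\eta})$ in $L^\infty$ and $O(|t|^{-3/4})$ in $L^4$. \qed

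\section{Proof of Theorem~\ref{main}}\label{nonlin}

The map $B\mapsto-\mathcal RB(\mathcal R^{-1}x,-t)$, where $\mathcal R$ is the rotation by $\pi$ about the $x_1$-axis, preserves \eqref{EMHD} and fixes $e_3$. So we only consider forward times, and it is convenient to prescribe the data at $t=1$. We prove {\it a priori} estimates first, and then turn to uniqueness and existence.

The constants are chosen in the following order. A large integer $M$ and a small $\theta>0$ are absolute, and are fixed in Lemma~\ref{energy} and Proposition~\ref{bilinear}. We set
$$
\beta:=\theta/16,\qquad\eta:=\beta/100.
$$
Then $N$ is taken large and $n:=4N$. Finally $\eps$ is small and $\eps_1:=\eps^{3/4}$. Implicit constants never depend on $\eps$ or on the time of existence.

\subsection{Vector fields and weights}
Let $Z^\alpha$ denote a word of length $|\alpha|$ in
$$
\partial_1,\quad\partial_2,\quad\partial_3,\quad\widetilde\Omega:=\Omega-e_3\times,\quad S:=x\cdot\nabla+2t\partial_t.
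$$
These operators preserve divergence free fields. The first four commute with $A$ and are derivations of $Q$. For the last one,
$$
(\partial_t+A)S=(S+2)(\partial_t+A),\qquad(S+2)Q(u,w)=Q(Su,w)+Q(u,Sw).
$$
Therefore
\begin{equation}\label{Zeq}
(\partial_t+A)Z^\alpha b=-\sum Q(Z^{\alpha_1}b,Z^{\alpha_2}b),
\end{equation}
where the sum is over all splittings of $\alpha$ into two complementary subwords.

Let $\PP$ be the Leray projection, $K^{-1}:=K(-\Delta)^{-1}$, and let $f(t):=e^{tA}b(t)$ be the profile. For divergence free $u$ we have $[A,x_j]u=\delta_{j3}Ku+e_j\times\partial_3u$ and $K(e_j\times u)=-\partial_ju$. Hence
$$
\PP[A,x_j]u=V_ju,\qquad V_j:=\delta_{j3}K-\partial_3\partial_jK^{-1},
$$
and $\PP x_j-tV_j$ commutes with $\partial_t+A$ on such fields. We define $W=(W_1,W_2,W_3)$ by
$$
W_j:=\PP(x_jb)-tV_jb=e^{-tA}\PP(x_jf).
$$
Since $\PP(x_ju)=x_ju-\nabla\Delta^{-1}u_j$, we have
\begin{equation}\label{xf}
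\|xf\|_2\lesssim\|W\|_2+\|b\|_{\dot H^{-1}}
\end{equation}
and
\begin{equation}\label{beltrami}
tKb=x_3b-W_3-\nabla\Delta^{-1}b_3+t\partial_3^2K^{-1}b.
\end{equation}
The last identity says that, up to a term containing $\partial_3$, the current $Kb$ is nearly parallel to $b$.

Put $\|b\|_Y:=\||D|^{-1/8}b\|_{W^{8,4}}$. We suppose that $b$ is a solution on $[1,T_*]$, $T_*\ge2$, in the class of Theorem~\ref{main}, and that on this interval
\begin{align}
|Z^\alpha b(x,t)|&\le\eps_1t^{-1}\jb{x/t}^{-2},\qquad|\alpha|\le M+2,\label{B1}\\
\|b(t)\|_Y&\le\eps_1t^{-3/4+\eta},\label{B2}\\
\|W(t)\|_2&\le\eps_1t^{1/2}.\label{B3}
\end{align}
Our goal is to show that these bounds hold with $C\eps$ in place of $\eps_1$.

Because $S$ involves $\partial_t$, we interpolate on slabs $[T/2,T]\times\R^3$ with $T\ge2$. For a norm $X$ on such a slab, write $\|v\|_{X,j}:=\max_{|\alpha|\le j}\|Z^\alpha v\|_X$.

\begin{lemma}\label{interp}
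Let $0\le j\le l$, and let $X$ be $L^\infty_tL^2_x$ or $L^\infty_{t,x}$. Then, uniformly in $T$,
$$
\|v\|_{X,j}\lesssim\|v\|_X^{1-j/l}\|v\|_{X,l}^{j/l},\qquad
\|v\|_{L^{2l/j}_{t,x},j}\lesssim\|v\|_{L^\infty_{t,x}}^{1-j/l}\|v\|_{L^2_{t,x},l}^{j/l}.
$$
\end{lemma}

\begin{proof}
Each $Z$ generates a one parameter group. For the first four fields the group acts by measure preserving maps of each time slice. The orbits $(e^hx,e^{2h}t)$ of $S$ cross the slab in a parameter interval of fixed length, with Jacobian comparable to one. Taylor's formula along the orbits gives $\|Zv\|_X^2\lesssim\|v\|_X(\|v\|_X+\|Z^2v\|_X)$. The one dimensional Gagliardo--Nirenberg inequality on each orbit, followed by H\"older's inequality, gives
$$
\|Zv\|_{L^p}^2\lesssim\|v\|_{L^q}\big(\|v\|_{L^r}+\|Z^2v\|_{L^r}\big),\qquad\tfrac2p=\tfrac1q+\tfrac1r,\quad q,r\ge 2.
$$
In either case the left-hand sides $N_j$ in the statement satisfy $N_j^2\lesssim N_{j-1}N_{j+1}$, which implies the result.
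\end{proof}

\subsection{Energy estimates}
Let $\cA w:=Q(w,e_3+b)$. This operator is skew-symmetric, because $\langle\cA w,\tilde w\rangle=\int(Kw\times B)\cdot K\tilde w$. The equation \eqref{eq} reads $\partial_tb+\cA b=0$. If $\dv w=0$, then
\begin{equation}\label{Qform}
Q(u,w)=w\cdot\nabla Ku-Ku\cdot\nabla w.
\end{equation}

Set $\varrho:=\jb{x_3/t}^{-1}$. We call a matrix pseudodifferential operator $\cL(t)$ {\it admissible} if its symbol satisfies
$$
|\partial_x^\nu\partial_\xi^\gamma\ell(t,x,\xi)|\lesssim\eps_1t^{-1}\varrho^2\jb\xi^{1-|\gamma|}.
$$
Only a fixed finite number of derivatives will be used, and $M$ is chosen so that they are available. By \eqref{B1}, first order differential operators whose coefficients are components of $Z^\alpha b$, $|\alpha|\le2$, are admissible.

\begin{lemma}\label{energy}
Let $1\le t_0\le t_1\le2t_0$, and suppose that on $[t_0,t_1]$
\begin{equation}\label{coef}
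|\partial^\nu b|\le3\eps_1t^{-1}\jb{x/t}^{-2},\qquad|\nu|\le M+2.
\end{equation}
Let $w$ be a finite family of vector fields, bounded and weakly continuous in $L^2$, that solves $\partial_tw+\cA w=\cL w+F$ with $\cL$ admissible. If $\eps_1$ is small, then
$$
\|w(t_1)\|_2\le(1+C\eps_1)\|w(t_0)\|_2+C\int_{t_0}^{t_1}\big(\|F\|_2+t^{-1}\|\dv w\|_2\big)\,dt.
$$
\end{lemma}

\begin{proof}
We have $|\partial^\nu\varrho|\lesssim\varrho$ and $\varrho(x)\lesssim\varrho(y)\jb{x-y}$, uniformly in $t\ge1$. So the calculus of $S_{1,0}$ symbols with weight $\varrho$ applies uniformly \cite[Sections 18.4--18.6]{H3}. Conjugating by $(1-h\Delta)^{-1}$ preserves admissibility and changes $\cA$ by an admissible operator, uniformly in $0<h<1$. We may therefore assume that $w\in H^2$.

Write $\Lambda:=\jb D$ and $\mathcal N:=t^{-1}\|\varrho\Lambda^{1/2}w\|_2^2$. If $\cL$ is admissible, then $\varrho^{-1}\Lambda^{-1/2}\cL\Lambda^{-1/2}\varrho^{-1}$ has norm $O(\eps_1/t)$ on $L^2$, and so
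\begin{equation}\label{adm}
|\langle\cL w,w\rangle|\lesssim\eps_1\mathcal N.
\end{equation}
Let $m:=\arctan(x_3/t)$, so that $\partial_3m=t^{-1}\varrho^2$ and $|\partial_tm|\le t^{-1}$. Define
$$
\cM:=\tfrac12\big(mK\Lambda^{-1}+K\Lambda^{-1}m\big).
$$
This is symmetric and of order zero, and
$$
\frac d{dt}\langle\cM w,w\rangle=\big\langle(\partial_t\cM+[\cA,\cM])w,w\big\rangle+2\langle\cM w,\cL w+F\rangle.
$$

The principal symbol of $\cA-A$ is $(ib\cdot\xi)(i\xi\times)$, which commutes with that of $\cM$. Hence $[\cA-A,\cM]$ is admissible, and so is $\cM\cL$. Next,
\begin{gather*}
[A,m]=t^{-1}\varrho^2(K+e_3\times\partial_3)+(\partial_3^2m)\,e_3\times,\\
K(K+e_3\times\partial_3)w=-\Delta w-\partial_3^2w+(\nabla+e_3\partial_3)\dv w.
\end{gather*}
As $K\Lambda^{-1}$ commutes with $A$, it follows that
\begin{align*}
\langle[A,\cM]w,w\rangle&\ge t^{-1}\langle\varrho^2\Lambda^{-1}(-\Delta-\partial_3^2)w,w\rangle-Ct^{-1}\|w\|_2(\|w\|_2+\|\dv w\|_2)\\
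&\ge\mathcal N-Ct^{-1}\|w\|_2(\|w\|_2+\|\dv w\|_2).
\end{align*}

Now let $E:=\|w\|_2^2-C_0\eps_1\langle\cM w,w\rangle=(1+O(\eps_1))\|w\|_2^2$. We have $\frac d{dt}\|w\|_2^2=2\langle\cL w+F,w\rangle$. Take $C_0$ large compared with the constant in \eqref{adm}, and then $\eps_1$ small. The terms containing $\mathcal N$ then have a nonpositive sum, so that
$$
E'\lesssim\eps_1t^{-1}E+E^{1/2}\big(\|F\|_2+t^{-1}\|\dv w\|_2\big).
$$
Gronwall's inequality completes the proof.
\end{proof}

\begin{lemma}\label{weights}
If \eqref{coef} holds on $[1,T_*]$, then $\|\jb x^kb(t)\|_{H^{n-k}}\lesssim\eps t^{k+\eta}$ there, for $0\le k\le n$.
\end{lemma}

\begin{proof}
Let $w$ be the family of the $x^\mu\partial^\nu b$ with $|\mu|=k$ and $|\nu|\le n-k$, and let $X_k:=\|w\|_2$. Then
$$
(\partial_t+\cA)(x^\mu\partial^\nu b)=[\cA,x^\mu]\partial^\nu b+x^\mu[\cA,\partial^\nu]b.
$$
The first term on the right, and also $\dv w$, are $O(\sum_{j<k}X_j)$ in $L^2$.

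By \eqref{Qform}, the second term consists of products of two derivatives of $b$, of total order $|\nu|+2$. If one factor has order $|\nu|+1$, the other has order one. Such terms have the form $\cL w+O(\sum_{j<k}X_j)$ with $\cL$ admissible. In the other terms both orders lie between $2$ and $|\nu|$. We apply the Gagliardo--Nirenberg inequality to $\nabla^2b$ on unit cubes, multiply by the weight and sum. This bounds them by $\|\nabla^2b\|_\infty\sum_{j\le k}X_j$. Lemma~\ref{energy} now gives
\begin{equation}\label{Xk}
\sup_{[t_0,t_1]}X_k\le(1+C\eps_1)X_k(t_0)+Ct_0\sum_{j<k}\sup_{[t_0,t_1]}X_j,\qquad t_0\le t_1\le2t_0.
\end{equation}
We iterate over dyadic intervals and use induction on $k$.
\end{proof}

In particular, $\|b\|_{X^n}\lesssim\eps$ on $[1,2]$. We can use the equation to eliminate time derivatives, and $n=4N$. So the norms estimated in the rest of this section are finite, and they are $O(\eps)$ for $t\le2$.

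\begin{lemma}\label{fields}
We have $\|Z^\alpha b(t)\|_2\lesssim\eps t^\eta$ for $|\alpha|\le N$.
\end{lemma}

\begin{proof}
Let $w$ be the family of these $Z^\alpha b$, and work on $[T/2,T]$ with $2\le T\le T_*$. In \eqref{Zeq}, the term with $\alpha_1=\alpha$ is part of $\cA w$. By \eqref{Qform}, the others are products of two words applied to $b$, with lengths $j,l\le N+1$ and $j+l\le N+2$. If one length is $N+1$, the other is at most one, and the product has the form $\cL w$ with $\cL$ admissible.

Let $F$ be the sum of the products with $j,l\le N$. If one length is at most two, we use \eqref{B1} directly. Otherwise we use H\"older's inequality and the second estimate of Lemma~\ref{interp}, applied to $v=(Z^\alpha b)_{|\alpha|\le2}$ with top order $N-2$. In both cases
$$
\|F\|_{L^2_{t,x}}\lesssim\|b\|_{L^\infty_{t,x},2}\|w\|_{L^2_{t,x}}\lesssim\eps_1T^{-1}\|w\|_{L^2_{t,x}}.
$$
Thus $\int\|F\|_2\,dt\lesssim\eps_1\sup\|w\|_2$. Lemma~\ref{energy} gives $\sup_{[T/2,T]}\|w\|_2\le(1+C\eps_1)\|w(T/2)\|_2$, and we iterate.
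\end{proof}

We record some consequences. By \eqref{B2},
\begin{equation}\label{dtf}
\|\partial_tf\|_{L^2\cap\dot H^{-1}}=\|Q(b,b)\|_{L^2\cap\dot H^{-1}}\lesssim\|b\|_Y^2\le\eps_1^2t^{-3/2+2\eta}.
\end{equation}
Since $S$ commutes with $e^{tA}$, we have $x\cdot\nabla f=e^{tA}Sb-2t\partial_tf$. Hence
\begin{equation}\label{low}
\|b\|_{\dot H^{-1}}\lesssim\eps,\qquad\|x\cdot\nabla f\|_2\lesssim\eps t^\eta.
\end{equation}

\subsection{Bilinear estimates}
We say that $\cB$ is a {\it vertical term} if it is a finite sum of divergence free expressions
$$
m_0(D)\big[m_1(D)\partial_3b\otimes m_2(D)b\big].
$$
Here the $m_i$ are matrix symbols, homogeneous and smooth away from the origin. The degree of $m_0$ is one, and the degrees of $m_1$ and $m_2$ are zero or one. By \eqref{B2}, the integral of $\|\cB\|_{H^1}$ over $[T/2,T]$ is $O(T^{-1/2+2\eta})$. The next proposition gains a fixed power.

\begin{prop}\label{bilinear}
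Let $\cB$ be a real vertical term and $2\le T\le T_*$. On $[T/2,T]$ we can write $\cB=(\partial_t+A)H+F$, where $\dv H=0$ and
$$
\sup_{[T/2,T]}\|H\|_{H^3}+\int_{T/2}^T\|F\|_{H^1}\,dt\lesssim\eps_1^2T^{-1/2-\beta}.
$$
\end{prop}

\begin{proof}
Let $R:=T^\theta$. In this proof the exponent in $R^C$ is always absolute. Denote by $p$ the frequency of $\partial_3b$, by $q$ that of the other factor, and put $\xi=p+q$.

{\bf Removing the extreme frequencies}. We apply smooth cutoffs, one factor at a time, to restrict to the compact set
$$
\cG_R:=\big\{(p,q):\ |p|,|q|\le2R,\quad|p_3|,|q|,|p+q|\ge R^{-1}\big\}.
$$
Each discarded term is estimated in $H^1$ by an $L^4\times L^4$ bound. If $|p|$ or $|q|$ exceeds $R$, we gain $R^{-1}$ by using one more derivative. If $|p_3|\lesssim R^{-1}$, we gain $R^{-1}$ from the factor $\partial_3$. If $|\xi|\lesssim R^{-1}$, we gain $R^{-1}$ from $m_0$. If $|q|\lesssim R^{-1}$, we gain $R^{-1/8}$ from the definition of $Y$. We put these terms into $F$. Their total contribution is $O(\eps_1^2T^{-1/2+2\eta-\theta/8})$, which is acceptable.

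{\bf Decomposing the symbol}. Call a symbol $a(p,q)$ {\it tame} if it is smooth, supported in $\cG_R$, and its derivatives up to a fixed large order are $O(R^C)$. The inverse Fourier transform of such a symbol has $L^1$ norm $O(R^C)$. So the associated bilinear operator satisfies
\begin{equation}\label{tame}
\|B_a(v_1,v_2)\|_{H^3}\lesssim R^C\|v_1\|_{r_1}\|v_2\|_{r_2},\qquad\tfrac1{r_1}+\tfrac1{r_2}=\tfrac12.
\end{equation}

Let $\chi$ be a smooth cutoff equal to one on $R^{-1}\le|p|\le2R$ and supported in $(2R)^{-1}\le|p|\le4R$. What remains of $\cB$ is a finite sum of terms $B_a(u_1,u_2)$. Here $u_i$ is a component of $\chi(D)\Pi_{s_i}b$, the symbol $a$ is tame with values in the range of $\Pi_s(\xi)$, and $s,s_1,s_2$ are signs. By \eqref{B2}, \eqref{dtf} and Bernstein's inequality,
\begin{equation}\label{ui}
\begin{aligned}
\|u_i\|_4+\|u_i\|_\infty&\lesssim R^C\eps_1T^{-3/4+\eta},\\
\|(\partial_t+is_i\omega(D))u_i\|_2&\lesssim\eps_1^2T^{-3/2+2\eta}.
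\end{aligned}
\end{equation}
Define
\begin{equation}\label{res}
\begin{aligned}
\Phi&:=s\omega(p+q)-s_1\omega(p)-s_2\omega(q),\\
E_1&:=q\cdot\big(s_1\nabla\omega(p)-s_2\nabla\omega(q)\big),\\
E_2&:=p\cdot\big(s_1\nabla\omega(p)-s_2\nabla\omega(q)\big).
\end{aligned}
\end{equation}
By Lemma~\ref{nores} in the appendix, $G:=\Phi^2+E_1^2+q_3^2E_2^2$ does not vanish on $\cG_R$. The function $R\mapsto\max_{\cG_R}G^{-1}$ is increasing and semialgebraic, so it is $O(R^C)$ \cite[Proposition 2.6.1]{BCR}. Writing $a=(a/G)G$, we obtain
$$
a=\Phi a_0+E_1a_1+q_3E_2a_2
$$
with $a_0,a_1,a_2$ tame.

{\bf The term containing $\Phi$}. Take $H:=-iB_{a_0}(u_1,u_2)$. This lies in the range of $\Pi_s$, where $A=is\omega(D)$. The difference $B_{\Phi a_0}(u_1,u_2)-(\partial_t+A)H$ consists of two terms in which one $u_i$ is replaced by $(\partial_t+is_i\omega(D))u_i$. By \eqref{tame} and \eqref{ui}, the contribution of $H$ and of these terms is $O(R^C\eps_1^2T^{-5/4+3\eta})$.

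{\bf The term containing $E_1$}. Write $u_i=e^{-is_it\omega(D)}h_i$, so that $h_i$ is a component of $\chi(D)\Pi_{s_i}f$. With $\xi$ fixed and $q=\xi-p$, we have $E_1=q\cdot\nabla_p(s_1\omega(p)+s_2\omega(q))$. We integrate by parts in $p$. When the derivative falls on $\widehat{h_2}(q)$, it is the scaling field. When it falls on $\widehat{h_1}(p)$, we multiply and divide by $p_3$, which preserves tameness. Thus $tB_{E_1a_1}(u_1,u_2)$ is a sum of terms
$$
B_{\tilde a}(u_1,u_2),\qquad B_{\tilde a}\big(u_1,e^{-is_2t\omega(D)}x\cdot\nabla h_2\big),\qquad B_{\tilde a}\big(\partial_3e^{-is_1t\omega(D)}x_jh_1,u_2\big)
$$
with tame symbols $\tilde a$. By \eqref{low}, \eqref{tame} and \eqref{ui}, the first two contribute $O(R^C\eps_1^2T^{-3/4+2\eta})$ to $\int\|F\|_{H^1}dt$.

For the third, \eqref{xf}, \eqref{B3} and \eqref{low} give $\|x_jh_1\|_2\lesssim R^C\eps_1T^{1/2}$. Also
$$
\|\partial_t(x_jh_1)\|_2\lesssim R^C\big(T\|Q(b,b)\|_2+\|xQ(b,b)\|_2\big)\lesssim R^C\eps_1^2T^{-1/2+2\eta}.
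$$
Here we used \eqref{dtf} where $|x|\le RT$. Where $|x|>RT$ we used \eqref{B1} and Lemma~\ref{weights} with $k=N$. Lemma~\ref{str} and Minkowski's inequality now yield
$$
\|\partial_3e^{-is_1t\omega(D)}x_jh_1\|_{L^3_t([T/2,T],L^4_x)}\lesssim R^C\eps_1T^{1/2+2\eta}.
$$
By H\"older's inequality in time, the third term contributes at most a constant times
$$
R^C\eps_1^2\,T^{-1}\,T^{2/3}\,T^{-3/4+\eta}\,T^{1/2+2\eta}=R^C\eps_1^2T^{-7/12+3\eta}.
$$

{\bf The term containing $E_2$}. This is treated in the same way, with the two factors exchanged. The derivative $\partial_3$ needed for Lemma~\ref{str} is now supplied by the factor $q_3$.

Since $\eta\le\theta$, we can fix an absolute $\theta\le1/24$ so small that $R^CT^{-7/12+3\eta}\le T^{-13/24}$. All the contributions are then acceptable. Finally we take real parts.
\end{proof}

\subsection{The weighted estimate}
The interactions within the plane $\xi_3=0$ are not covered by Proposition~\ref{bilinear}. We handle them with \eqref{beltrami}.

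\begin{prop}\label{Wprop}
We have $\|W(t)\|_{H^1}\lesssim\eps t^{1/2-\beta}$ on $[1,T_*]$. Moreover, if $2\le T\le T_*$, then
\begin{equation}\label{incr}
\|f(t)-f(t')\|_2\lesssim\eps_1^2T^{-1/2-\beta},\qquad t,t'\in[T/2,T].
\end{equation}
\end{prop}

\begin{proof}
We start from $(\partial_t+A)W_j=-\PP(x_jQ(b,b))+tV_jQ(b,b)$ and
$$
x_jQ(b,b)=Q(x_jb,b)-K\big((e_j\times b)\times b\big)-e_j\times(Kb\times b).
$$
As $K$ annihilates gradients, $Q(x_jb,b)=Q(W_j,b)+tQ(V_jb,b)$. Therefore
\begin{equation}\label{W1}
\partial_tW_j+\cA W_j=t\big[V_jQ(b,b)-Q(V_jb,b)\big]+\cE.
\end{equation}
Here and below, $\cE$ denotes terms with $\|\cE\|_{H^1}\lesssim\|b\|_{W^{2,\infty}}\|b\|_{H^2}\lesssim\eps_1^2t^{-1+\eta}$.

The part $-\partial_3\partial_jK^{-1}$ of $V_j$ contributes to the bracket the vertical term
$$
-\partial_j\PP\,\partial_3(Kb\times b)+K(\partial_j\partial_3b\times b).
$$
If $j=3$, the bracket also contains $KQ(b,b)-Q(Kb,b)$. For divergence free $u$ and $w$, with summation over $k$,
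$$
K(u\times w)-Ku\times w-u\times Kw=w_k\nabla u_k-u_k\nabla w_k.
$$
We take the curl of this with $u=Kb$ and $w=b$, so that $u\times Kw=0$. This gives
$$
KQ(b,b)-Q(Kb,b)=-2\nabla(Kb)_k\times\nabla b_k.
$$
Now multiply by $t$ and substitute \eqref{beltrami}. The factor $x_3$ disappears, because $\nabla(x_3b_k)\times\nabla b_k=b_k\,e_3\times\nabla b_k$. We are left with
$$
t\big[KQ(b,b)-Q(Kb,b)\big]=2\nabla(W_3)_k\times\nabla b_k-2tK\big((\partial_3^2K^{-1}b)_k\nabla b_k\big)+\cE.
$$
Altogether, \eqref{W1} becomes
$$
\partial_tW+\cA W=\cL W+t\cB+\cE,
$$
where $\cB$ is vertical and $\cL$ is a first order operator with coefficients $\nabla b$.

On $[T/2,T]$, take $H$ and $F$ from Proposition~\ref{bilinear} and put $\widetilde W:=W-tH$. This is divergence free, and
$$
\partial_t\widetilde W+\cA\widetilde W=\cL\widetilde W+\big[tF-H-tQ(H,b)+t\cL H+\cE\big].
$$
By \eqref{B1}, the bracket is $O(\eps_1^2T^{1/2-\beta})$ in $L^1_tH^1_x$. Differentiating the equation once only adds admissible terms in the family $(\widetilde W,\nabla\widetilde W)$. So Lemma~\ref{energy} gives
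$$
\|W(T)\|_{H^1}\le(1+C\eps_1)\|W(T/2)\|_{H^1}+C\eps_1^2T^{1/2-\beta},
$$
and the first claim follows by iteration.

For the second claim, take the cross product of \eqref{beltrami} with $b$. This gives
$$
Q(b,b)=-t^{-1}K\big((W_3+\nabla\Delta^{-1}b_3)\times b\big)+K(\partial_3^2K^{-1}b\times b).
$$
The first term is $O(\eps_1^2t^{-3/2-\beta})$ in $L^2$, by \eqref{B1}, \eqref{low} and the first claim. The second is vertical. Since $\partial_tf=-e^{tA}Q(b,b)$, Proposition~\ref{bilinear} yields \eqref{incr}.
\end{proof}

This improves \eqref{B3}.

\subsection{Decay estimates}
Lemma~\ref{fields} controls powers of $S$, whereas Theorem~\ref{linear} requires powers of $x\cdot\nabla$. To pass from one to the other we average in time. Fix $\chi\in C_c^\infty(1/2,1)$ with integral one. For $2\le2^m\le T_*$ let
$$
\bar f_m:=\int\chi(\tau)f(2^m\tau)\,d\tau,\qquad g_1:=\bar f_1,\qquad g_m:=\bar f_m-\bar f_{m-1}.
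$$
Let $Z_0^\alpha$ be the word $Z^\alpha$ with $S$ replaced by $x\cdot\nabla$. The operator $t\partial_t$ commutes with all the fields. So we can write $x\cdot\nabla=S-2t\partial_t$ and move the powers of $t\partial_t$ onto $\chi$. By Lemma~\ref{fields},
\begin{equation}\label{Z0}
\|Z_0^\alpha\bar f_m\|_2\lesssim\eps2^{\eta m},\qquad|\alpha|\le N.
\end{equation}
The same then holds for $\Gamma^\alpha\bar f_m$, as $\Omega-\widetilde\Omega$ is a constant matrix.

Given $2\le T\le T_*$, choose $m_*$ with $2^{m_*}\le T<2^{m_*+1}$. On $[T/2,T]$ we decompose
\begin{equation}\label{split}
b=e^{-tA}\bar f_{m_*}+r=\sum_{m\le m_*}\sum_\lambda e^{-tA}P_\lambda g_m+r.
\end{equation}

{\bf The main term}. Put $g_m^\lambda(x):=\lambda^{-3/2}(P_\lambda g_m)(x/\lambda)$, which has frequency comparable to one. By \eqref{dtf}, interpolated with \eqref{Z0} when $\lambda\ge1$,
\begin{equation}\label{A0}
\|g_m^\lambda\|_2\lesssim\eps\min(\lambda,\lambda^{-\eta N})\,2^{(-1/2+3\eta)m}.
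\end{equation}
By \eqref{xf}, \eqref{low} and Proposition~\ref{Wprop},
$$
\|\jb xg_m^\lambda\|_2\lesssim\lambda\big(\|g_m\|_{\dot H^{-1}}+\|xg_m\|_2\big)\lesssim\eps\lambda\,2^{(1/2-\beta)m}.
$$
H\"older's inequality then gives
$$
\|\jb x^{1/2+2\eta}g_m^\lambda\|_2\lesssim\eps\min(\lambda,\lambda^{1-\eta N/3})\,2^{(4\eta-\beta/2)m}.
$$
Next, for $|\alpha|\le\eta N$,
$$
\|\jb x^{1/2+\eta}\Gamma^\alpha g\|_2\lesssim\|\jb x^{1/2+2\eta}g\|_2^{1-\eta}\Big(\sum_{|\gamma|\le N}\|\Gamma^\gamma g\|_2\Big)^\eta.
$$
To see this, localize smoothly to $\jb x\sim2^j$ and apply the spectral theorem to the commuting skew-adjoint operators $x\cdot\nabla+3/2$ and $\Omega$. The sum over $j$ converges since $(1/2+2\eta)(1-\eta)>1/2+\eta$. Combining this with \eqref{Z0}, and taking $N$ large, we conclude that
\begin{equation}\label{Dsum}
\sum_{|\alpha|\le M+2}\|\Gamma^\alpha g_m^\lambda\|_{\cD}\lesssim\eps\min(\lambda^{1-\eta},\lambda^{-M-10})\,2^{-\beta m/4}.
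\end{equation}

We have $Z^\alpha e^{-tA}=e^{-tA}Z_0^\alpha$ and
$$
e^{-tA}P_\lambda g_m(x)=\lambda^{3/2}(e^{-\lambda^2tA}g_m^\lambda)(\lambda x).
$$
On functions with frequency comparable to one, $\Pi_\pm$ and $\partial_j$ are bounded with respect to $\|\cdot\|_{\cD}$. Thus Theorem~\ref{linear} and \eqref{Dsum} give, for $|\alpha|\le M+2$,
\begin{equation}\label{piece}
\begin{aligned}
|Z^\alpha e^{-tA}P_\lambda g_m|&\lesssim\eps\min(\lambda^{1/4},\lambda^{-1})\,2^{-\beta m/4}\big(t^{-1}\jb{x/t}^{-2}+t^{-1-\eta/2}\big),\\
\|e^{-tA}P_\lambda g_m\|_Y&\lesssim\eps\min(\lambda^{1/8},\lambda^{-1})\,2^{-\beta m/4}\,t^{-3/4+\eta}.
\end{aligned}
\end{equation}
These bounds are summable in $\lambda$ and $m$.

{\bf The remainder}. By \eqref{incr}, Lemma~\ref{fields} and \eqref{Z0}, we have on $[T/2,T]$
$$
\|r\|_2\lesssim\eps T^{-1/2-\beta},\qquad\|Z^\alpha r\|_2\lesssim\eps T^\eta\quad(|\alpha|\le N).
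$$
Lemma~\ref{interp} gives $\|Sr\|_2\lesssim\eps T^{-1/2}$. So by \eqref{dtf},
$$
\|x\cdot\nabla(e^{tA}r)\|_2\le\|Sr\|_2+2t\|\partial_tf\|_2\lesssim\eps T^{-1/2+2\eta}.
$$
Now Lemma~\ref{crude}, rescaled to frequency $\lambda$, yields
$$
\|P_\lambda r\|_\infty\lesssim\eps\lambda^{1/2+2\eta}T^{-1-\beta/2+2\eta}.
$$
Together with the $L^2$ bound, this gives $\|P_\lambda r\|_4\lesssim\eps\lambda^{1/4+\eta}T^{-3/4-\beta/2}$. We use these estimates for $\lambda\le T^\eta$, and the $H^N$ bound for $\lambda>T^\eta$. It follows that
$$
\|r\|_\infty\lesssim\eps T^{-1-\beta/3},\qquad\|r\|_Y\lesssim\eps T^{-3/4}.
$$
By Sobolev embedding, $\|Z^\alpha r\|_\infty\lesssim\eps T^\eta$ for $|\alpha|\le N-2$. So Lemma~\ref{interp} gives
\begin{equation}\label{rinf}
\|Z^\alpha r\|_\infty\lesssim\eps T^{-1-\beta/4},\qquad|\alpha|\le M+2.
\end{equation}

{\bf Conclusion}. We have shown that $\|b\|_Y\lesssim\eps t^{-3/4+\eta}$, which improves \eqref{B2}, and that
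$$
|Z^\alpha b|\lesssim\eps\big(t^{-1}\jb{x/t}^{-2}+t^{-1-\eta/2}\big),\qquad|\alpha|\le M+2.
$$
This improves \eqref{B1} where $\jb{x/t}\le t^{\eta/4}$. Elsewhere we expand $Z^\alpha$, eliminate the time derivatives with the equation, and use Lemma~\ref{weights} with $k=2N$ and Sobolev embedding. The result is
$$
|Z^\alpha b|\lesssim\eps t^{2M+5}\jb{x/t}^{M+2-2N}.
$$
For large $N$ this is $O(\eps t^{-1}\jb{x/t}^{-2})$ when $\jb{x/t}>t^{\eta/4}$. Thus \eqref{B1}--\eqref{B3} hold with $C\eps$ in place of $\eps_1$.

\subsection{Uniqueness}
Let $b$ and $\tilde b$ be two solutions and $w:=b-\tilde b$. By \eqref{Qform},
$$
\partial_tw+\cA w=K\tilde b\cdot\nabla w-w\cdot\nabla K\tilde b.
$$
Both $\cA$ and $K\tilde b\cdot\nabla$ are skew-symmetric. So $\frac d{dt}\|w\|_2^2\lesssim\|\nabla^2\tilde b\|_\infty\|w\|_2^2$, and solutions with the same data coincide.

\subsection{Existence and scattering}
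Suppose that $b(t_0)\in X^n$ is divergence free and satisfies \eqref{coef} with $\eps_1$ in place of $3\eps_1$. For $0<h<1$ consider
$$
\partial_tb+Ab+Q(b,b)=-h\Delta^2b.
$$
The space $X^n$ is an algebra, and $Q(b,b)=K\dv(b\otimes b)$. For $t\le 1$, the operator $\nabla^2e^{-ht\Delta^2}$ has norm $O_h(t^{-1/2})$ on $X^n$. So the contraction principle provides a solution for as long as its $X^n$ norm stays bounded.

We repeat the proof of \eqref{Xk} for this equation. The new term adds to $E'$ at most $-ch\|w\|_{H^2}^2+Ch\|w\|_2^2$. The commutators $h[\Delta^2,x^\mu]\partial^\nu b$ are $O(h\sum_{j<k}X_j)$ in $H^{-2}$, so they add at most $ch\|w\|_{H^2}^2+Ch\sum_{j<k}X_j^2$. Hence, uniformly in $h$,
$$
\|b(t)\|_{X^n}\le C(t_0)\|b(t_0)\|_{X^n}
$$
as long as $t\le2t_0$ and \eqref{coef} holds. The equation then bounds $\partial_tb$ in $X^{n-4}$, so \eqref{coef} persists for a time independent of $h$. If $t_0=1$ and $\|b(1)\|_{X^n}=\eps$, it persists on all of $[1,2]$, by Sobolev embedding and $\eps\ll\eps_1$. The embedding $X^n\subset X^{n-1}$ is compact, so we can let $h\to0$ along a subsequence and obtain a solution of \eqref{eq}.

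We now have a solution on $[1,2]$ that satisfies \eqref{B1}--\eqref{B3} with $C\eps\le\eps_1/2$ in place of $\eps_1$. The norms in these bounds are continuous in time. Whenever the bounds hold on $[1,T_*]$, they hold with $\eps_1/2$, and the solution extends past $T_*$. By Lemma~\ref{weights} it stays bounded in $X^n$ on bounded intervals. Hence the solution is global and has the stated decay.

Summing \eqref{incr} over dyadic intervals, $f(t)$ converges in $L^2$ to a limit $f_\infty$, at the rate $\eps t^{-1/2-\beta}$. Interpolating \eqref{incr} with $\|f(t)\|_{H^n}\lesssim\eps t^\eta$ shows that the dyadic increments are also summable in $H^{n/2}$, with sum $O(\eps)$. Undoing the time translation, $f^+=e^{-A}f_\infty$, and the proof is complete. \qed

\section{Proof of Theorem~\ref{beam}}\label{asym}

We keep the data at $t=1$. This is harmless, because the convergence will be locally uniform in $s$, and the symbol of $e^{-A}$ is the identity on $\xi_3=0$.

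We claim that, for scalar $g$ with $\widehat g\in C_c^\infty(\R^3\setminus\{0\})$,
\begin{equation}\label{lim}
\lim_{t\to\infty}t\,(e^{\mp it\omega(D)}g)(y,st)=\mathbf 1_{\pm s>0}\,\frac{|s|}{4\pi^2}\int_0^{2\pi}e^{i|s|y\cdot e_\varphi}\,\widehat g(|s|e_\varphi,0)\,d\varphi
\end{equation}
locally uniformly. A neighbourhood of the axis contributes $O(t^{-3/2})$ to the integral, by \eqref{hess}. Away from the axis we use cylindrical coordinates $(\rho,\varphi,\xi_3)$. The phase $\xi_3(s\mp|\xi|)$ is stationary in $(\rho,\xi_3)$ only at $(\pm s,0)$. There its value is zero, and its Hessian has determinant $-1$ and signature zero. Stationary phase gives \eqref{lim}.

Now let $\widehat g$ be supported in $\{1/2\le|\xi|\le2\}$ with $\|g\|_{\cD}<\infty$. By \eqref{modes} and \eqref{l1}, $\widehat g$ is continuous off the axis and locally bounded there by $C\|g\|_{\cD}$. Take a Schwartz function $\psi$ with $\psi(0)=1$ and compactly supported Fourier transform. Then $\psi(\cdot/R)g\to g$ in $\|\cdot\|_{\cD}$ as $R\to\infty$, and these approximations have Fourier transforms in $C_c^\infty$. By Theorem~\ref{linear}, \eqref{lim} extends to $g$, and by scaling to the components of every $\Pi_\pm P_\lambda g_m$.

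We have $f_\infty=\sum_mg_m$. By \eqref{Dsum}, the series $\sum_m\widehat{g_m}$ converges locally uniformly off the axis. In \eqref{split}, $t\,r\to0$ uniformly by \eqref{rinf}, and \eqref{piece} allows us to pass to the limit term by term. This proves the formula for $U_s$. The frequencies in $U_s$ have length $|s|$ and lie in the range of $\Pi_{\sgn s}$, so $\nabla\times U_s=sU_s$.

Finally let $b_0=\eps\phi$, and choose $\xi\ne0$ with $\xi_3=0$ and $\widehat\phi(\xi)\ne0$. For $m\ge2$, the bound \eqref{dtf} contains the factor $\eps_1^2=\eps^{3/2}$. Keeping it in the proof of \eqref{A0}, we obtain \eqref{Dsum} with $\eps^{9/8}$ in place of $\eps$. Hence $\sum_{m\ge2}|\widehat{g_m}(\xi)|\lesssim_\xi\eps^{9/8}$. For $t\le2$ we have $|\partial_t\widehat f(\xi)|\lesssim|\xi|\,\|Kb\times b\|_1\lesssim_\xi\eps^2$. So $\widehat{g_1}(\xi)=\eps\widehat\phi(\xi)+O(\eps^2)$, and
$$
\widehat{f_\infty}(\xi)=\eps\widehat\phi(\xi)+O(\eps^{9/8})\ne0
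$$
for small $\eps$. One of the projections $\Pi_\pm$ of this vector is nonzero. By uniqueness of the Fourier transform of a measure, $U_s\not\equiv0$ for $s=|\xi|$ or for $s=-|\xi|$. \qed

\section{Appendix: The resonances}

\begin{lemma}\label{nores}
Let $p$, $q$ and $p+q$ be nonzero, with $p_3\ne0$. Then, for any choice of signs in \eqref{res}, the quantities $\Phi$, $E_1$ and $q_3E_2$ do not all vanish.
\end{lemma}

\begin{proof}
Put $\kappa=s|p+q|$, $\kappa_1=s_1|p|$ and $\kappa_2=s_2|q|$, all of which are nonzero. Let
$$
\varpi:=p\cdot q=\tfrac12(\kappa^2-\kappa_1^2-\kappa_2^2).
$$
Since $s_1\nabla\omega(p)=\kappa_1e_3+p_3p/\kappa_1$, and similarly for $q$, we have
\begin{align*}
\Phi&=p_3(\kappa-\kappa_1)+q_3(\kappa-\kappa_2),\\
E_1&=p_3\varpi/\kappa_1+q_3(\kappa_1-2\kappa_2),\\
E_2&=p_3(2\kappa_1-\kappa_2)-q_3\varpi/\kappa_2.
\end{align*}
Suppose that $\Phi=E_1=q_3E_2=0$. If $q_3=0$, then $\kappa=\kappa_1$ and $\varpi=0$. This forces $\kappa_2=0$, which is excluded. So $q_3\ne0$ and $E_2=0$.

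If $\kappa=\kappa_1$, then also $\kappa=\kappa_2$ and $\varpi=-\kappa^2/2$. The equations $E_1=E_2=0$ become $p_3+2q_3=2p_3+q_3=0$, contradicting $p_3\ne0$.

So $\kappa\ne\kappa_1$, and $(p_3,q_3)$ is a nonzero multiple of $(\kappa-\kappa_2,\kappa_1-\kappa)$. The equations $E_1=E_2=0$ now say that
\begin{align*}
G_1&:=2\varpi(\kappa-\kappa_2)+2\kappa_1(\kappa_1-\kappa)(\kappa_1-2\kappa_2)=0,\\
G_2&:=2\varpi(\kappa-\kappa_1)+2\kappa_2(\kappa_2-\kappa)(\kappa_2-2\kappa_1)=0.
\end{align*}
With $\tau:=\kappa_1+\kappa_2$ and $\delta:=\kappa_1-\kappa_2$, expanding gives
$$
G_1-G_2=\delta(\kappa^2+\delta^2-2\kappa\tau),\qquad G_1+G_2=\kappa^2(2\kappa-\tau)+\delta^2(3\tau-4\kappa).
$$
If $\delta=0$, the second expression vanishes only for $\kappa=\tau/2=\kappa_1$, which we have ruled out. Hence $\delta^2=\kappa(2\tau-\kappa)$, and then $G_1+G_2=6\kappa(\kappa-\tau)^2$. It follows that $\kappa=\tau$ and $\delta^2=\tau^2$. This means that $\kappa_1\kappa_2=0$, a contradiction.
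\end{proof}

\end{document}
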